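\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{No closed-form formula for the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove by differential algebra that Onsager's formula has no counterpart in three dimensions, and none in two dimensions with a magnetic field. The zero-field free energy of the Ising model on the cubic lattice is not an elementary or Liouvillian function of its three couplings, at either high or low temperature. At low temperature, neither the free energy nor the spontaneous magnetization satisfies any algebraic partial differential equation, which rules out even formulas containing arbitrary analytic functions of two variables. The free energy on the square lattice, as a function of temperature and field, satisfies no algebraic partial differential equation either.
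\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Ising model is the basic model of a phase transition. In 1944 Onsager \cite{Onsager} computed its free energy on the square lattice, with arbitrary horizontal and vertical couplings and no magnetic field. Extending his formula to the cubic lattice, or to a nonzero field, has been among the best-known open problems of statistical mechanics ever since \cite{Baxter,VPRL}. Formulas continue to be proposed and refuted one at a time \cite{Zhang,WMFC}. We will show that neither extension exists in closed form.

For couplings $K=(K_1,\dots,K_d)$ and a field $h$, the dimensionless \emph{free energy} of the model on $\Z^d$ is
\[
f_d(K;h)=\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\log\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\biggl(\sum_{i=1}^dK_i\sum_{u,\,u+e_i\in\Lambda}\sigma_u\sigma_{u+e_i}+h\sum_{u\in\Lambda}\sigma_u\biggr),
\]
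where $\Lambda$ runs over cubes. The \emph{spontaneous magnetization} is $M_d(K)=\partial_hf_d(K;0^+)$. The inverse temperature has been absorbed into $K$ and $h$, so large couplings mean low temperature. Onsager's formula reads
\begin{equation}\label{eq:onsager}
f_2(K;0)=\log2+\frac1{8\pi^2}\int_{[0,2\pi]^2}\log\Bigl(\cosh2K_1\cosh2K_2-\sum_{i=1}^2\sinh2K_i\cos\alpha_i\Bigr)\,d\alpha,
\end{equation}
and the two problems it left behind are the following.

\begin{problem}\label{prob:3d}
Express $f_3(K_1,K_2,K_3;0)$ and $M_3(K_1,K_2,K_3)$ in closed form.
\end{problem}

\begin{problem}\label{prob:field}
Express $f_2(K_1,K_2;h)$ in closed form, at least when $K_1=K_2$.
\end{problem}

A closed form usually means an elementary function or, if antiderivatives are permitted, a Liouvillian function. An impossibility theorem ought to permit \eqref{eq:onsager} and the special functions of mathematical physics as well, so we use a much larger class. Let $E_0$ be the field generated over $\C$ by the independent variables and their exponentials. An \emph{$r$-tower} is a chain
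\[
E_0\subseteq E_1\subseteq\dots\subseteq E_m
\]
of fields of meromorphic germs at a point, each closed under partial differentiation, in which every step is of one of two types:
\begin{enumerate}[\upshape (a)]
\item $E_i$ has finite transcendence degree over $E_{i-1}$;
\item $E_i$ is generated over $E_{i-1}$ by the germs $(\partial^\kappa\Phi)(g_1,\dots,g_r)$ for all multi-indices $\kappa$, where $g_1,\dots,g_r\in E_{i-1}$ and $\Phi$ is an \emph{arbitrary} analytic function of $r$ variables.
\end{enumerate}
We call the elements of such towers \emph{$r$-Liouvillian}. Steps of type (a) include algebraic operations, exponentials, logarithms, and antiderivatives, so Liouvillian functions are $0$-Liouvillian. They also include solutions of holonomic linear systems. Hence \eqref{eq:onsager} and its analogs with any number of angular variables are $0$-Liouvillian, their derivatives being periods of rational functions. Steps of type (b) add the gamma function when $r=1$, and every convergent two-variable $q$-series when $r=2$.

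An analytic function is \emph{differentially transcendental} if it and all its partial derivatives are algebraically independent over the rational functions of its variables, i.e., if it satisfies no nontrivial algebraic partial differential equation.

\begin{theorem}\label{thm:main}
There are constants $0<K_*<K^*$ such that each of the following functions is differentially transcendental:
\begin{enumerate}[\upshape (i)]
\item $f_3(K_1,K_2,K_3;0)$ and $M_3(K_1,K_2,K_3)$, for $K_1,K_2,K_3>K^*$;
\item $f_3(K_1,K_1,K_3;0)$, both for $K_1,K_3>K^*$ and for $0<K_1,K_3<K_*$;
\item $f_2(K_1,K_1;h)$, for $K_1>0$ and $h>0$.
\end{enumerate}
The functions in (i) are not $2$-Liouvillian, and those in (ii) and (iii) are not $1$-Liouvillian, at any point of the stated regions. Moreover, $f_3(K_1,K_2,K_3;0)$ is not $1$-Liouvillian at any point of $(0,K_*)^3$. In particular, none of these functions is elementary or Liouvillian.
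\end{theorem}

Thus Problems~\ref{prob:3d} and \ref{prob:field} have no solution in this class. Section~\ref{sec:cases} records the two cases that do have closed forms, namely $d=1$, and $d=2$ with $h=0$. Section~\ref{sec:other} treats all higher dimensions, as well as fixed interactions with an irrational ratio, where the temperature is the only variable. We do not decide whether the one-variable specialization $f_3(K_1,K_1,K_1;0)$ has a closed form. Nor do we exclude infinite series or general definite integrals that depend on three parameters.

In regarding a hypothetical formula as a tower of differential fields, we follow Wang and Lim \cite{WL}, who proved that the Riemannian logarithm of the Stiefel manifold has no closed form. They descend the tower one step at a time, and refute the relation left at the bottom on an explicit family of special configurations. Their descent uses a theorem of Rosenlicht and ends in an algebraic equation. Ours uses a theorem of Kolchin and ends in a differential equation. We refute that equation using nearly rectangular droplets at low temperature and combs at high temperature.

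Several earlier results point toward unsolvability. Barahona \cite{Barahona} and Istrail \cite{Istrail} proved NP-hardness for three-dimensional Ising problems whose couplings vary from bond to bond, which says nothing about the function $f_3$. Chiba \cite{Chiba} proved that quantum Ising models in two or more dimensions have no nontrivial local conserved quantities. Isakov \cite{Isakov} proved that at low temperature $f_d$ has no analytic continuation through $h=0$, but such singularities also occur in Liouvillian functions. Closest to our work is the numerical test of Guttmann and Enting \cite{GE,Guttmann}: expand an anisotropic model in one coupling and look for ever more poles in the other. Rechnitzer \cite{Rechnitzer} made this test rigorous for self-avoiding polygons, thereby excluding linear differential equations. Such expansions for the cubic Ising model were studied in \cite{HMOV}, and our Lemma~\ref{lem:high} proves that they have infinitely many poles. To our knowledge, neither free energy in Theorem~\ref{thm:main} was previously proved to be non-Liouvillian.

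\section{Proof of Theorem~\ref{thm:main}}

Two lemmas of differential algebra come first. Let $\Delta=\{\delta_1,\dots,\delta_p\}$ be a nonempty set of commuting derivations and write $\Delta^\kappa=\delta_1^{\kappa_1}\cdots\delta_p^{\kappa_p}$. An element $g$ is \emph{$\Delta$-algebraic} over a field $E$ if the family $(\Delta^\kappa g)_\kappa$ is algebraically dependent over $E$. We need the following theorem \cite[Chapter~II, Section~8]{Kolchin}. In an extension of a $\Delta$-field $E$ of characteristic zero, the elements that are $\Delta$-algebraic over $E$ form a $\Delta$-subfield, and every element that is $\Delta$-algebraic over this subfield belongs to it.

\begin{lemma}\label{lem:descent}
Let $E_0\subseteq\dots\subseteq E_m$ be an $r$-tower, and let $\Delta$ consist of $r+1$ commuting vector fields with coefficients in $E_0$. If $g$ is $\Delta$-algebraic over $E_m$, in particular if $g\in E_m$, then $g$ is $\Delta$-algebraic over $\C$.
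\end{lemma}

\begin{proof}
Put $E_{-1}=\C$, so that $E_{-1}\subseteq E_0$ is of type (a). Every $E_i$ is stable under $\Delta$. We show by descending induction that $g$ is $\Delta$-algebraic over every $E_i$. By Kolchin's theorem, to pass from $i$ to $i-1$ it suffices that $E_i$ be generated by elements that are $\Delta$-algebraic over $E_{i-1}$.

In a step of type (a), every infinite family in $E_i$ is algebraically dependent over $E_{i-1}$, so this is clear. In a step of type (b), each generator has the form $\eta=\Psi(g_1,\dots,g_r)$. By the chain rule, the $r+1$ elements $\delta\eta$, $\delta\in\Delta$, lie in the $E_{i-1}$-span of the $r$ elements $(\partial_j\Psi)(g_1,\dots,g_r)$. They are therefore linearly dependent over $E_{i-1}$.
\end{proof}

The use of differential transcendence against functions of fewer variables goes back to Hilbert and Ostrowski \cite{Ostrowski}. The next lemma is a version of a recursion of Hurwitz \cite{Hurwitz}.

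Let $\Bbbk$ be a field of characteristic zero and $R$ a commutative $\Bbbk$-algebra. Suppose each member of $\Delta$ acts on $R[[s]]$ as $c\,s\partial_s+\delta$, with $c\in\Bbbk$ and $\delta$ a $\Bbbk$-derivation of $R$. Replacing $s\partial_s$ by $n$ turns $\Delta^\kappa$ into an operator $\Delta_n^\kappa$ on $R$.

\begin{lemma}\label{lem:recursion}
If $F=\sum_{n\ge1}F_ns^n\in R[[s]]$ is $\Delta$-algebraic over $\Bbbk$, then there are an integer $\nu\ge0$ and finitely many $g_\kappa\in R$, not all zero, with the following property. For every $n>\nu$,
\[
\cL(n)F_n\coloneqq\sum_\kappa g_\kappa\,\Delta_n^\kappa F_n
\]
is a $\Bbbk$-linear combination of products $\prod_i\Delta_{n_i}^{\kappa^{(i)}}F_{n_i}$ in which $1\le n_i<n$ and $\sum_in_i=n+\nu$.
\end{lemma}

\begin{proof}
For a polynomial $P$ over $\Bbbk$ in indeterminates $Y_\kappa$, let $P[F]$ be its value at $Y_\kappa=\Delta^\kappa F$. Choose $P\ne0$ of least total degree with $P[F]=0$, and let $P_\kappa=\partial P/\partial Y_\kappa$. By minimality, the series $P_\kappa[F]$ are not all zero. Let $\nu$ be their least order in $s$, and let $g_\kappa$ be the coefficient of $s^\nu$ in $P_\kappa[F]$. With $T=\sum_{j\ge n}F_js^j$, Taylor's formula gives
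\[
P[F-T]=-\sum_\kappa P_\kappa[F]\,\Delta^\kappa T+O(s^{2n}).
\]
Now compare the coefficients of $s^{n+\nu}$, noting that $n+\nu<2n$.
\end{proof}

We apply these lemmas to the classical series expansions of the model, which we now recall. For the \emph{low-temperature expansion} we treat $d=3$, $h=0$ and $d=2$, $h>0$ together. For a finite set $A\subseteq\Z^d$, let $p_i(A)$ be the number of maximal runs of $A$ in the direction $e_i$. Set $x=e^{-4K_1}$, $y=e^{-4K_2}$, and
\[
\bigl(z,\omega(A)\bigr)=\begin{cases}\bigl(e^{-4K_3},\,p_3(A)\bigr)&\text{if }d=3,\\ \bigl(e^{-2h},\,|A|\bigr)&\text{if }d=2.\end{cases}
\]
Impose plus boundary conditions and record a configuration by its set $A$ of minus spins. Exactly $2p_i(A)$ bonds in the direction $e_i$ join unequal spins. Thus, with
\[
W_\Lambda=\sum_{A\subseteq\Lambda}x^{p_1(A)}y^{p_2(A)}z^{\omega(A)},\qquad
\widetilde W_\Lambda=\sum_{A\subseteq\Lambda}|A|\,x^{p_1(A)}y^{p_2(A)}z^{\omega(A)},
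\]
we have \cite[Chapter~3]{FV}
\begin{equation}\label{eq:low}
f_d=\sum_{i=1}^dK_i+h+F,\qquad M_3=1-2\widetilde F,\qquad
F=\lim_\Lambda\frac{\log W_\Lambda}{|\Lambda|},\qquad
\widetilde F=\lim_\Lambda\frac{\widetilde W_\Lambda}{|\Lambda|W_\Lambda}.
\end{equation}
For the \emph{high-temperature expansion}, set $v_i=\tanh K_i$, and let $\Xi_\Lambda$ be the average over $\sigma$ of $\prod(1+v_i\sigma_u\sigma_{u+e_i})$, the product being over all bonds. Then
\begin{equation}\label{eq:high}
f_3(K;0)=\log2+\sum_{i=1}^3\log\cosh K_i+H(v_1,v_2,v_3),\qquad H=\lim_\Lambda\frac{\log\Xi_\Lambda}{|\Lambda|}.
\end{equation}

The convergence theorem for cluster expansions \cite{KP}, applied as in \cite[Section~5.7]{FV}, gives an $\varepsilon>0$ with the following property. For complex $x,y,z$, respectively $v_1,v_2,v_3$, of modulus less than $\varepsilon$, the expressions under the limits in \eqref{eq:low} and \eqref{eq:high} are holomorphic and bounded uniformly in $\Lambda$. In \eqref{eq:high}, $\Lambda$ may be any box, free or periodic in each direction. By Vitali's theorem, $F$, $\widetilde F$, and $H$ are holomorphic on these polydiscs, and their Taylor coefficients are the limits of the finite-volume ones. We choose $K^*$ and $K_*$ so that the regions in (i) and (ii) lie in the polydiscs.

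Substitute $x=st$ and $y=s/t$, and write $F=\sum_{n\ge1}F_n(t,z)s^n$ and $\widetilde F=\sum_{n\ge1}\widetilde F_n(t,z)s^n$. Although $z$ is small, it is the \emph{highest} powers of $z$ that we can compute. Put
\[
q=z^{-1},\qquad\Pi(q)=\prod_{i\ge1}(1-q^i)^{-4},\qquad G(t,q)=\Pi(q)\sum_{j\in\Z}t^{2j}q^{j^2}.
\]
The count by four corner partitions used below is familiar from the enumeration of polyominoes of minimal perimeter \cite{Kurz}.

\begin{lemma}\label{lem:low}
The coefficients $F_n$ and $\widetilde F_n$ lie in $\C[t^{\pm1},z]$ and have degree at most $n^2/4$ in $z$. For $m\ge2$,
\[
q^{m^2}F_{2m}=G+O(q^m),\qquad q^{m^2}\widetilde F_{2m}=(m^2-q\partial_q)G+O(q^m).
\]
\end{lemma}

\begin{proof}
Expand $\log W_\Lambda$ and $\widetilde W_\Lambda/W_\Lambda$ in powers of $W_\Lambda-1$. Each term comes from a tuple of nonempty sets. Intersect these sets with the planes parallel to $e_1,e_2$, and split the intersections into connected components. This produces polyominoes $B_1,\dots,B_k$. If $B_i$ has an $a_i\times b_i$ bounding box, then
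\[
n_i\coloneqq p_1(B_i)+p_2(B_i)\ge a_i+b_i\ge2,\qquad |B_i|\le a_ib_i\le n_i^2/4.
\]
The exponent of $s$ in the term is $n=\sum n_i$, and that of $z$ is at most $\sum|B_i|\le n^2/4$. The exponent of $t$ is at most $n$ in absolute value. This proves the first assertion.

Let $n=2m$. If $k\ge2$, then $\sum n_i^2/4\le(m-1)^2+1\le m^2-m$. If $k=1$ and $a_1+b_1<2m$, then $|B_1|\le m^2-m$. So a power of $z$ above $m^2-m$ can only come from a single polyomino $B$ whose bounding box is $(m-j)\times(m+j)$ for some $j\in\Z$, and whose rows and columns are intervals. If $B$ misses $l$ cells of its box, then $|B|=m^2-j^2-l$, so the relevant range is $j^2+l<m$. Each such shape has $(1+o(1))|\Lambda|$ translates in $\Lambda$. It therefore contributes $t^{2j}z^{|B|}$ to $F_{2m}$ and $|B|\,t^{2j}z^{|B|}$ to $\widetilde F_{2m}$.

Since $l<m-|j|$, the polyomino contains a full row and a full column of its box. As its rows and columns are intervals, the missing cells form four Young diagrams, one at each corner. Conversely, four corner diagrams of total size $l<m-|j|$ are separated by a full row and a full column, and removing them leaves such a polyomino. The number of shapes with given $j$ and $l$ is thus the coefficient of $q^l$ in $\Pi$, and both formulas follow.
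\end{proof}

We will twice use the following observation. Suppose $\mathcal M(j)$ is a linear differential operator with Laurent polynomial coefficients that depends polynomially on $j$, and $Y$ is a power series in $q$. Then
\begin{equation}\label{eq:poly}
\mathcal M(j)Y=O(q^{j-C})\text{ for all large integers }j\quad\Longrightarrow\quad\mathcal M(j)Y=0\text{ for all }j.
\end{equation}
Indeed, each coefficient of $\mathcal M(j)Y$ is a polynomial in $j$ with infinitely many zeros. Here and below, $C$ denotes a constant independent of the large parameter.

\begin{lemma}\label{lem:linear}
Neither $G(t,q)$ nor $G(1,q)$ is annihilated by a nonzero linear differential operator with Laurent polynomial coefficients in its variables.
\end{lemma}

\begin{proof}
The series $\Pi(q)$ and $G(1,q)$ have integer coefficients and radius of convergence one. By the P\'olya--Carlson theorem \cite{Carlson}, such a series is either rational or has the unit circle as a natural boundary. Their coefficients are at least the partition numbers, which grow faster than any polynomial, so they are not rational. A solution of a linear equation with Laurent polynomial coefficients has no natural boundary. Hence neither series satisfies such an equation.

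Now suppose that $\sum_{i\le I}t^i\mathcal M_i(q,t\partial_t,q\partial_q)$ annihilates $G(t,q)$, where the sum is finite and $\mathcal M_I\ne0$. The coefficient of $t^{I+2j}$ gives
\[
\sum_{l\ge0}q^{(j+l)^2}\mathcal M_{I-2l}\bigl(q,\,2(j+l),\,(j+l)^2+q\partial_q\bigr)\Pi=0.
\]
For $j>0$ this implies $\mathcal M_I(q,2j,j^2+q\partial_q)\Pi=O(q^{2j-C})$. By \eqref{eq:poly}, the left side vanishes for every $j$. The substitution $(j,Y)\mapsto(2j,j^2+Y)$ is invertible, so the operator is nonzero for some $j$. This contradicts the first paragraph.
\end{proof}

At high temperature the obstruction is a different one. Write $H(v,v,w)=\sum_{n\ge1}H_n(w)v^n$. The proof of the next lemma uses two standard devices, the Rayleigh quotient and the inversion relation for transfer matrices \cite{Stroganov}.

\begin{lemma}\label{lem:high}
Every $H_n$ belongs to $\Q(w)$. Let $N\ge4$ be even and let $\zeta$ be a primitive $N$th root of unity. Then $H_n$ is regular at $\zeta$ for $n<2N-2$, while $H_{2N-2}$ has a simple pole there.
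\end{lemma}

\begin{proof}
\emph{Step 1: The transfer matrix.} Let $\Gamma$ be a finite subgraph of $\Z^2$, with a variable $v_e$ on each edge. For a vertex set $S$, put $\sigma_S=\prod_{u\in S}\sigma_u$. Give the functions of the spins the bilinear form for which the $\sigma_S$ are orthonormal. Let $V$ be multiplication by $\prod_e(1+v_e\sigma_e)$, and let $D\sigma_S=w^{|S|}\sigma_S$. Both operators are symmetric. The equations
\begin{equation}\label{eq:eigen}
V\psi=\lambda D^{-1}\psi,\qquad\langle1,\psi\rangle=1
\end{equation}
have a unique solution in power series in the $v_e$ over $\Q(w)$ with constant terms $\psi_0=1$ and $\lambda_0=1$. Indeed, with subscripts denoting homogeneous parts, they amount to $\langle1,\psi_n\rangle=0$ and
\begin{equation}\label{eq:pert}
(D^{-1}-1)\psi_n+\lambda_n=\sum_{j=1}^nV_j\psi_{n-j}-\sum_{j=1}^{n-1}\lambda_jD^{-1}\psi_{n-j},\qquad n\ge1.
\end{equation}
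Solving \eqref{eq:pert} requires division only by the factors $w^{-|S|}-1$ with $S\ne\varnothing$.

Uniqueness has three consequences. First, the coefficient of a monomial $\prod v_e^{\mu_e}$ in $\psi$ or $\lambda$ is the same for every $\Gamma$ containing the support of $\mu$. Second, $\psi$ and $\lambda$ are multiplicative under disjoint unions of graphs, so $\log\lambda$ contains only monomials with connected support. Third, the solution is unchanged on reversing one spin together with the signs of the adjacent $v_e$. Let $\partial\mu$ be the set of vertices of odd degree in the multigraph $\mu$. Then the coefficient of $\prod v_e^{\mu_e}$ in $\psi$ is a multiple of $\sigma_{\partial\mu}$, and that in $\lambda$ is zero unless $\partial\mu=\varnothing$.

When $\Gamma$ is a square box and all $v_e=v$, we have $\Xi_{\Gamma\times\Z/L\Z}=\operatorname{tr}(DV)^L$. For small positive $v$ and $w$, the dominant eigenvalue of $DV$ is $\lambda$. Letting $L\to\infty$ and then $\Gamma\uparrow\Z^2$ gives
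\begin{equation}\label{eq:Hn}
H_n(w)=\lim_\Gamma\frac{[v^n]\log\lambda}{|\Gamma|},
\end{equation}
where $|\Gamma|$ counts vertices. Thus $H_n$ is the sum of the coefficients in $\log\lambda$ of the connected monomials of degree $n$, one from each of the finitely many translation classes. In particular $H_n\in\Q(w)$, and principal parts at $\zeta$ also converge in \eqref{eq:Hn}.

\smallskip
\emph{Step 2: The residue is a sum of squares.} Put $k=N-1$. The coefficient of a monomial in $\psi$ or $\lambda$ is regular at $\zeta$ unless some component of its support has at least $N$ vertices. So all coefficients of degree less than $k$ are regular, and in degree $k$ a pole requires $\mu$ to be a tree with $N$ vertices.

Set all $v_e=v$, and let $\psi_n$ now denote the coefficient of $v^n$. By \eqref{eq:pert},
\[
\rho_S(w)\coloneqq(w^{-|S|}-1)\langle\sigma_S,\psi_k\rangle
\]
is regular at $\zeta$ for $S\ne\varnothing$. If $N$ divides $|S|$, only coefficients with a pole contribute to $\rho_S(\zeta)$. In that case $\rho_S(\zeta)=0$ unless $|S|=N$, and then it is a sum over those spanning trees of $S$ in $\Z^2$ in which every degree is odd. It is invariant under translation and independent of the box containing $S$.

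Let $\phi=\sum_{n<k}\psi_nv^n$ and $A=V-\lambda D^{-1}$. As $A$ is symmetric and $A\psi=0$,
\[
\langle\phi,A\phi\rangle=\langle\psi-\phi,A(\psi-\phi)\rangle=v^{2k}\langle\psi_k,(1-D^{-1})\psi_k\rangle+O(v^{2k+1}).
\]
Solving for $\lambda$ and taking logarithms, we get
\[
\log\lambda=\log\frac{\langle\phi,V\phi\rangle}{\langle\phi,D^{-1}\phi\rangle}+v^{2k}\sum_{S\ne\varnothing}\frac{\rho_S(w)^2}{w^{-|S|}-1}+O(v^{2k+1}).
\]
All coefficients of the first term on the right are regular at $\zeta$. Hence $H_n$ is regular at $\zeta$ for $n<2k$, and $H_{2k}$ has at most a simple pole, with
\begin{equation}\label{eq:res}
\Res_{w=\zeta}H_{2k}=-\frac\zeta N\sum_S\rho_S(\zeta)^2.
\end{equation}
Here $S$ runs over the translation classes of connected $N$-element subsets of $\Z^2$.

\smallskip
\emph{Step 3: Each $\rho_S(\zeta)$ is real.} We have $D(1/w)=D(w)^{-1}$, and $V(-v)V(v)$ is the scalar $c=\prod_e(1-v^2)$. By \eqref{eq:eigen}, the vector $\psi^*=D^{-1}\psi=\lambda^{-1}V\psi$ satisfies
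\[
V(-v)\psi^*=(c/\lambda)\,D(1/w)^{-1}\psi^*,\qquad\langle1,\psi^*\rangle=1.
\]
Uniqueness gives $\psi(-v,1/w)=D(w)^{-1}\psi(v,w)$. The coefficient of $v^k\sigma_S$ then yields
\[
\rho_S(1/w)=(-1)^{k+1}\rho_S(w)=\rho_S(w),
\]
as $k$ is odd. Since $\rho_S\in\Q(w)$ and $1/\zeta=\overline\zeta$, the number $\rho_S(\zeta)$ is real. So there is no cancellation in \eqref{eq:res}, and one nonzero term suffices.

\smallskip
\emph{Step 4: A comb.} Write $N=2\ell+2$ and take
\[
S=\{(i,0):0\le i\le\ell+1\}\cup\{(i,(-1)^i):1\le i\le\ell\}.
\]
The subgraph $\Gamma$ induced on $S$ is a tree, consisting of a spine and $\ell$ teeth, and all its degrees are $1$ or $3$. Let $\tau(w)\sigma_S$ be the coefficient of $\prod_{e\in\Gamma}v_e$ in $\psi$. Since $S$ has no other spanning tree, $\rho_S(\zeta)=\lim_{w\to\zeta}(w^{-N}-1)\tau(w)$.

Work modulo the squares $v_e^2$, with $0<|w|<1$. Every nonempty set of edges of a tree has at least two vertices of odd degree, so $\lambda=1$. We claim that $\psi=\lim_{L\to\infty}(DV)^L1$. In expanding the product, give each selected edge $e$ the time $t_e\ge1$ of the factor that supplies it, counted from the left. The $i$th factor $D$ contributes one $w$ for each vertex of odd degree in $\{e:t_e\ge i\}$. The total exponent is at least $2\max t_e$, so the limit exists. It satisfies \eqref{eq:eigen}, which proves the claim.

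Now select all the edges. A leaf on the edge $e$ contributes $w^{t_e}$, and a vertex whose edges have times $t\le t'\le t''$ contributes $w^{t-t'+t''}$. Consider a spine vertex whose two spine edges have times $a\le b$. Including the leaf of its tooth and summing over the time $i$ of the tooth gives
\[
\sum_{1\le i<a}w^{2i+b-a}+\sum_{a\le i\le b}w^{a+b}+\sum_{i>b}w^{2i+a-b}=T(a,b),
\]
where
\[
T(a,b)\coloneqq\frac{w^2}{1-w^2}\,w^{|a-b|}+|a-b|\,w^{a+b}.
\]
Regard $T$ as an operator on functions of $a\ge1$, and put $\epsilon_j(a)=w^{(2j-1)a}$. The two ends of the spine are leaves, so
\[
\tau(w)=\sum_{a\ge1}w^a\,(T^\ell\epsilon_1)(a).
\]

Let $\mathcal O$ be the ring of rational functions of $w$ that are regular at $\zeta$, and let $U_j$ be the $\mathcal O[a]$-span of $\epsilon_1,\dots,\epsilon_j$. For $1\le j\le\ell$, the element $1-w^{2j}$ is a unit of $\mathcal O$. Splitting sums at $b=a$ and summing geometric series shows that, for these $j$, the kernel $w^{|a-b|}$ maps $U_j$ into $U_j$, and the kernel $|a-b|w^{a+b}$ maps $U_j$ into $U_{j+1}$. Moreover, the identity
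\[
\sum_{b\ge1}|a-b|X^b=\frac{aX}{1-X}-\frac{X}{(1-X)^2}+\frac{2X^{a+1}}{(1-X)^2}
\]
with $X=w^{2j}$ gives $T\epsilon_j\in2w^{2j}(1-w^{2j})^{-2}\epsilon_{j+1}+U_j$. By induction,
\[
T^\ell\epsilon_1\in\Biggl(\prod_{j=1}^\ell\frac{2w^{2j}}{(1-w^{2j})^2}\Biggr)\epsilon_{\ell+1}+U_\ell.
\]
Summation against $w^a$ sends $U_\ell$ into $\mathcal O$ and $\epsilon_{\ell+1}$ to $1/(w^{-N}-1)$. Therefore
\[
\rho_S(\zeta)=\prod_{j=1}^\ell\frac{2\zeta^{2j}}{(1-\zeta^{2j})^2}\ne0.\qedhere
\]
\end{proof}

It remains to combine the lemmas. A differential equation would tie each coefficient of a series to its predecessors. But the highest terms of $F_{2m}$ are beyond the reach of the earlier $F_n$, and the pole of $H_{2N-2}$ at $\zeta$ is absent from the earlier $H_n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Low temperature.} Let $\Delta=\{s\partial_s,t\partial_t,z\partial_z\}$, and suppose $F$ is $\Delta$-algebraic over $\C$. Lemma~\ref{lem:recursion} with $R=\C[t^{\pm1},z]$ gives $\nu$ and an operator $\cL(n)$, which is a nonzero polynomial in $n$, $t\partial_t$, $z\partial_z$ with coefficients in $R$. The derivations do not raise degrees in $z$. If $n_i<n$ and $\sum n_i=n+\nu$, with $n>\nu+1$, then convexity gives $\sum n_i^2\le(n-1)^2+(\nu+1)^2$. So by Lemma~\ref{lem:low}, for large $m$,
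\[
\deg_z\cL(2m)F_{2m}\le\frac{(2m-1)^2+(\nu+1)^2}4\le m^2-m+C.
\]
Let $\mathcal M(m)=q^{m^2}\cL(2m)\,q^{-m^2}$. It is obtained from $\cL(n)$ by the invertible substitution $n\mapsto2m$, $z\partial_z\mapsto m^2-q\partial_q$. Hence it depends polynomially on $m$ and is nonzero for some $m$. The degree bound and Lemma~\ref{lem:low} give
\[
\mathcal M(m)G=O(q^{m-C}).
\]
By \eqref{eq:poly}, $\mathcal M(m)G=0$ for all $m$, contradicting Lemma~\ref{lem:linear}.

For $\widetilde F$, the same argument produces the operator $\mathcal M(m)(m^2-q\partial_q)$, which is nonzero whenever $\mathcal M(m)$ is. For $K_1=K_2$, it applies with $t=1$, $R=\C[z]$, $\Delta=\{s\partial_s,z\partial_z\}$, and $G(1,q)$ in place of $G$. So none of $F$, $\widetilde F$, $F|_{t=1}$ is $\Delta$-algebraic over $\C$.

\smallskip
\emph{High temperature.} Let $\Delta=\{v\partial_v,\partial_w\}$, and suppose $H(v,v,w)$ is $\Delta$-algebraic over $\C$. Its Taylor coefficients are rational, so by linear algebra it is $\Delta$-algebraic over $\Q$. Lemma~\ref{lem:recursion} with $R=\Q(w)$ gives
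\[
\cL(n)=\sum_{j=0}^JP_j(n,w)\,\partial_w^j,\qquad P_j\in\Q(w)[n],\quad P_J\ne0.
\]
Let $N$ be large and even, $\zeta$ a primitive $N$th root of unity, and $n=2N-2$. The $P_j$ are regular at $\zeta$. By Lemmas~\ref{lem:recursion} and \ref{lem:high}, so is $\cL(n)H_n$. Since $\partial_w^jH_n$ has a pole of order exactly $j+1$, we must have $P_J(n,\zeta)=0$. The numerator of $P_J(n,\cdot)$ has rational coefficients and bounded degree, whereas the degree of $\zeta$ over $\Q$ tends to infinity with $N$. Hence $P_J(2N-2,\cdot)=0$ for all large even $N$, and so $P_J=0$, a contradiction.

\smallskip
\emph{From series to formulas.} By \eqref{eq:low} and \eqref{eq:high}, each function in (i)--(iii) agrees on an open set with an elementary function plus a nonzero multiple of one of the series just treated. By Kolchin's theorem it is not $\Delta$-algebraic over $\C$ there. The function is real-analytic throughout its region; in (iii), this is a theorem of Lebowitz and Penrose \cite{LP}. Each region is connected, so no germ of the function is $\Delta$-algebraic over $\C$.

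In each case, $\Delta$ is related to the coordinate vector fields by an invertible matrix over $E_0$. By Lemma~\ref{lem:descent} with $m=0$, the $\Delta$-derivatives of the function are algebraically independent over $E_0$. Those up to any given order are related to the ordinary partial derivatives up to that order by an invertible $E_0$-linear map. This proves differential transcendence. Since $|\Delta|=3$ in (i) and $|\Delta|=2$ in (ii) and (iii), Lemma~\ref{lem:descent} also excludes $2$-towers and $1$-towers, respectively.

Finally, suppose $f_3(K;0)$ is $1$-Liouvillian at a point of $(0,K_*)^3$. By Lemma~\ref{lem:descent}, $H$ is $\Delta$-algebraic over $\C$ for $\Delta=\{v_1\partial_{v_1}+v_2\partial_{v_2},\,\partial_{v_3}\}$. The relation extends to the whole polydisc. Both vector fields are tangent to the plane $v_1=v_2$, so the same relation holds for $H(v,v,w)$ and $\{v\partial_v,\partial_w\}$. We have just seen that this is impossible.
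\end{proof}

\section{Exceptional cases}\label{sec:cases}

We recall the known closed forms and explain why the proof leaves them alone. For $d=1$ and any field \cite[Chapter~2]{Baxter},
\[
f_1(K_1;h)=\log\Bigl(e^{K_1}\cosh h+\sqrt{e^{2K_1}\sinh^2h+e^{-2K_1}}\Bigr).
\]
A droplet is now an interval, whose boundary does not bound its length, so Lemma~\ref{lem:low} has no analog.

For $d=2$ and $h=0$, the free energy is \eqref{eq:onsager}, and below the critical temperature \cite[Chapter~7]{Baxter}
\[
M_2(K_1,K_2)=\bigl(1-(\sinh2K_1\sinh2K_2)^{-2}\bigr)^{1/8}.
\]
Here $z=1$, and no variable records the area of a droplet. A field records it, and so does a coupling to neighboring layers. This is why Problems~\ref{prob:3d} and \ref{prob:field} yield to the same argument. At high temperature, the cross-section $\Gamma$ of the planar model is a path. It contains no tree with $N\ge4$ vertices all of odd degree, so the sum in \eqref{eq:res} vanishes.

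\section{Other dimensions and fixed interactions}\label{sec:other}

In a given magnet the interaction strengths are fixed, and only the inverse temperature $\beta$ varies. Theorem~\ref{thm:main} extends to this setting, in every remaining dimension, provided the strengths are incommensurable. The degree argument below is an analog of Maillet's bound on the coefficients of series that solve algebraic differential equations \cite{Maillet}.

\begin{proposition}\label{prop:fixed}
Let $J,J'>0$ with $J'/J$ irrational. For large $\beta$, the functions
\[
\beta\mapsto f_d(\beta J,\dots,\beta J,\beta J';0)\quad(d\ge3),\qquad
\beta\mapsto f_d(\beta J,\dots,\beta J;\beta J')\quad(d\ge2)
\]
satisfy no algebraic differential equation, and hence are not Liouvillian. If $J'/J$ is transcendental, the same holds for $\beta\mapsto f_3(\beta J,\beta J,\beta J';0)$ at small $\beta$.
\end{proposition}

\begin{proof}
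For the first function let $b=d-1$ and $z=e^{-4\beta J'}$; for the second let $b=d$ and $z=e^{-2\beta J'}$. Put $s=e^{-4\beta J}$, so that $z=s^\theta$ with $\theta>0$ irrational. As in \eqref{eq:low}, the free energy is a linear function of $\beta$ plus a convergent series $F=\sum_{n\ge1}F_n(z)s^n$, where $n$ now records $p_1+\dots+p_b$.

Let $\gamma=b/(b-1)>1$. The Loomis--Whitney inequality \cite{LW} bounds $|B|^{b-1}$, for finite $B\subseteq\Z^b$, by the product of the sizes of its $b$ projections onto coordinate hyperplanes. These sizes are at most $p_1(B),\dots,p_b(B)$. Hence $|B|\le(n/b)^\gamma$ for $n=\sum_{i\le b}p_i(B)$, with equality for cubes. Cutting sets into connected pieces of $b$-dimensional layers, as in Lemma~\ref{lem:low}, gives $\deg F_n\le(n/b)^\gamma$. Terms with two or more pieces have strictly smaller degree, and terms with one piece have positive coefficients. So $\deg F_n=(n/b)^\gamma=m^b$ when $n=bm^{b-1}$.

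Suppose there is a differential equation in $\beta$. By Kolchin's theorem, we may drop the linear term and take constant coefficients. The exponents $i+\theta j$, for integers $i,j\ge0$, are distinct, so the equation holds for $F$ as a series in two independent variables, with $\Delta=\{s\partial_s+\theta z\partial_z\}$. Lemma~\ref{lem:recursion} gives
\[
\cL(n)=\sum_{j=0}^cz^jP_j(n+\theta z\partial_z)
\]
with polynomials $P_j$ and $P_c\ne0$. For large $n=bm^{b-1}$ we have $P_c(n+\theta m^b)\ne0$, and therefore
\[
(n/b)^\gamma+c=\deg\cL(n)F_n\le\frac{(n-1)^\gamma+(\nu+1)^\gamma}{b^\gamma}.
\]
This fails for large $n$, because $n^\gamma-(n-1)^\gamma\to\infty$.

For the last assertion, rescale so that $J=1$ and $J'=\theta$, and let $g_\theta(\beta)=f_3(\beta,\beta,\theta\beta;0)-\log2$. Its Taylor coefficients are polynomials in $\theta$ over $\Q$. Suppose it satisfies an algebraic differential equation. Both $\beta$ and the constants are $\{\beta\partial_\beta\}$-algebraic over $\Q$, so Kolchin's theorem gives a polynomial relation over $\Q$ among the $(\beta\partial_\beta)^jg_\theta$. As $\theta$ is transcendental, this relation holds identically in $\theta$. It is then a nontrivial equation for $f_3(K_1,K_1,K_3;0)$ in the operator $K_1\partial_{K_1}+K_3\partial_{K_3}$, contrary to Theorem~\ref{thm:main}(ii).
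\end{proof}

Proposition~\ref{prop:fixed} also excludes a Liouvillian formula in all the parameters, valid at low temperature, in any dimension not covered by Section~\ref{sec:cases}. By Lemma~\ref{lem:descent}, such a formula would give an equation with constant coefficients in the direction of one of these rays, and by analyticity the equation would hold on the ray itself.

\section{Conclusion}

Theorem~\ref{thm:main} disposes at once of every candidate solution to Problem~\ref{prob:3d} or \ref{prob:field} built from Onsager-type integrals and special functions of one variable, with no need to compare it against series data. It leaves room for exact results of other kinds, such as critical exponents, scaling limits, and infinite expansions. The natural next question concerns the isotropic zero-field function $f_3(K_1,K_1,K_1;0)$. We expect it to be differentially transcendental too, but both of our obstructions need a second variable or an irrational ratio.

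\end{document}
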